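\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\p}{\partial}
\newcommand{\tH}{\tilde H}
\newcommand{\hb}{\hat\beta}
\newcommand{\hc}{\hat c}
\newcommand{\nat}{\natural}

\begin{document}

\title{The Conley Conjecture and Finite Coverings}
\author{Claude}
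\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D40, 37J12, 37J46}

\begin{abstract}
We establish the Conley conjecture for a class of symplectic manifolds containing many uniruled ones, the simplest being $S^2\times\T^2$. Let $M$ be closed and weakly monotone, and assume that balls of any given radius become displaceable in a suitable finite covering of $M$. We show that every Hamiltonian diffeomorphism of $M$ has infinitely many periodic points, and has simple periodic orbits of arbitrarily large period if its fixed points are isolated. This applies to the product of any closed monotone manifold with a torus or a surface of positive genus, and to all symplectic forms on $S^2$-bundles over such surfaces. The proof compares two estimates for the shortest bar in the Floer barcodes of the coverings. Persistence of local Floer homology makes this bar grow linearly under iteration, unless new periodic orbits appear. A non-equivariant power operation, which dilates action windows, makes it grow sublinearly.
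\end{abstract}

\maketitle

\section{Introduction}

In this paper, we show that the fundamental group of a closed symplectic manifold can force every Hamiltonian diffeomorphism to have infinitely many periodic points, even when the manifold is covered by holomorphic spheres.

The unconditional existence of infinitely many periodic points is known as the Conley conjecture. Following the work of Salamon and Zehnder on the weakly non-degenerate case, \cite{SZ}, it was proved for surfaces of positive genus by Franks and Handel, \cite{FH}, for tori by Hingston, \cite{Hi}, and for symplectically aspherical manifolds by Ginzburg, \cite{Gi}. It was then extended to Calabi--Yau and negative monotone manifolds; see \cite{He,GG:rev} and references therein. All these cases are covered by a theorem of Ginzburg and G\"urel, \cite{GG:rev}: the conjecture holds unless some $A\in\pi_2(M)$ has $\omega(A)>0$ and $c_1(A)>0$.

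When such a class exists, the conjecture may fail, as it does for $S^2$, and the available results impose conditions on the diffeomorphism. For instance, the map is required to have more fixed points than necessary, the quantum homology being semisimple, \cite{Sh,AL}, or to have a symplectically degenerate maximum or a suitable non-contractible orbit, \cite{BSWX}. Ginzburg and G\"urel suggested in \cite{GG:gen} that the conjecture might nevertheless hold whenever $H_{odd}(M;\Z)\neq 0$. To the best of our knowledge, it has not been proved for any uniruled manifold, and in particular it has been open for $S^2\times\T^2$. The main result of this paper settles this case and many others.

\subsection{Main results}
\label{sec:results}

Let $(M,\omega)$ be a closed symplectic manifold. We fix a Riemannian metric on $M$ and pull it back, together with $\omega$, to all coverings. A compact set is \emph{displaceable} if some compactly supported Hamiltonian isotopy moves it off itself.

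\begin{Definition}
The manifold $M$ is \emph{virtually displaceable} if for every $R>0$ there is a finite covering $M'\to M$ in which all closed balls of radius $R$ are displaceable.
\end{Definition}

This property does not depend on the metric. Recall also that $M^{2n}$ is \emph{weakly monotone} if no $A\in\pi_2(M)$ has $\omega(A)>0$ and $3-n\leq c_1(A)<0$. All monotone manifolds and all manifolds of dimension at most six are weakly monotone.

\begin{Theorem}
\label{thm:main}
Let $M$ be closed, weakly monotone and virtually displaceable, let $\varphi=\varphi_H$ be a Hamiltonian diffeomorphism of $M$, and let $p$ be a prime. Then infinitely many points of $M$ are initial points of contractible periodic orbits of $H$ whose period is a power of $p$. In particular, $\varphi$ has infinitely many periodic points. If the fixed points of $\varphi$ are isolated, it has simple periodic orbits of arbitrarily large period.
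\end{Theorem}

Examples are provided by the next proposition. In its statement, $B$ is a closed K\"ahler manifold of positive dimension with non-positive sectional curvature and residually finite fundamental group, e.g., a flat torus or a surface of positive genus.

\begin{Proposition}
\label{prop:examples}
A closed symplectic manifold $(M,\omega)$ is virtually displaceable in each of the following cases:
\begin{itemize}
\item[(a)] $M=N\times B$, where $N$ is any closed symplectic manifold;
\item[(b)] $M$ fibers over a closed oriented surface of positive genus, and $\omega$ is non-degenerate on the fibers;
\item[(c)] there is a fibration $\pi\colon M\to B$ and $\omega=\tau+k\pi^*\omega_B$, where $\tau$ is closed and non-degenerate on the fibers and $k>k_0(\tau)$;
\item[(d)] there is a loop of symplectomorphisms of $M$ whose orbits are non-zero in $H_1(M;\R)$.
\end{itemize}
\end{Proposition}

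\begin{Corollary}
\label{cor:conley}
The Conley conjecture holds for $N\times B$ whenever $N$ is closed and monotone or $\dim (N\times B)\leq 6$. It also holds for every symplectic form on an $S^2$-bundle over a closed oriented surface of positive genus.
\end{Corollary}

\begin{proof}
All these manifolds are weakly monotone, since $\pi_2(B)=0$. A symplectic form on an $S^2$-bundle over a surface is non-degenerate on the fibers of some ruling; see \cite{LL,LM}. Thus (a) or (b) applies.
\end{proof}

By contrast, symplectic $S^2$-bundles over $S^2$ are toric, and the conjecture fails for them. Hence the corollary completely decides the question for $S^2$-bundles over surfaces.

Theorem \ref{thm:main} is deduced from an upper bound on an action gap, just as the aspherical Conley conjecture is in \cite{GG:gap}. Our gap is measured on the coverings of $M$. Fix a prime $p$ and take Floer homology over $\F_p$. From now on, \emph{all periodic orbits are contractible}. The $k$th iteration of $H$ is $H^{\nat k}_t=kH_{kt}$.

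For a finite covering $M'$, let $c(H;M')$ be the spectral invariant of the pull-back of $H$ associated with the fundamental class. When $H$ has finitely many one-periodic orbits, let $\beta_{\min}(H;M')$ be the length of the shortest finite bar in the barcode of this pull-back, or $\infty$ if there are no finite bars; see Section \ref{sec:bars}. Taking infima over all finite coverings, set
\[
\hb(H)=\inf_{M'}\beta_{\min}(H;M'),\qquad
\hc(H)=\inf_{M'}c(H;M'),\qquad
\hc_\infty(H)=\lim_{m\to\infty}\frac{\hc(H^{\nat p^m})}{p^m}.
\]
The last sequence is non-increasing and bounded below by $\min H$, so its limit is finite.

\begin{Theorem}
\label{thm:gap}
Let $M$ be closed, weakly monotone and virtually displaceable, and let $H$ have finitely many one-periodic orbits. Then
\[
\hb(H)\leq p\big(\hc(H)-\hc_\infty(H)\big).
\]
\end{Theorem}

The competing lower bound needs no displaceability. Following \cite{GG:gap}, we call $p$ \emph{admissible} for $H$ if no Floquet multiplier of a one-periodic orbit is a primitive $p$th root of unity.

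\begin{Proposition}
\label{prop:growth}
Let $M$ be closed and weakly monotone, and let $H$ have finitely many one-periodic orbits. Then $\hb(H)>0$. If, moreover, $p$ is admissible and every $p$-periodic orbit of $H$ is an iterated one-periodic orbit, then $\hb(H^{\nat p})\geq p\,\hb(H)$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P_m$ be the set of initial points of $p^m$-periodic orbits. Then $P_m\subset P_{m+1}$. Suppose that the union of these sets is finite. Replacing $H$ by $H^{\nat p^{m_0}}$ with $m_0$ large, we may assume that $P_m=P_0$ for all $m$ and that $p$ is admissible for every $H^{\nat p^m}$. Proposition \ref{prop:growth} and Theorem \ref{thm:gap}, applied to these iterations, give
\[
0<\hb(H)\leq \frac{\hb(H^{\nat p^m})}{p^m}\leq
p\left(\frac{\hc(H^{\nat p^m})}{p^m}-\hc_\infty(H)\right).
\]
This is impossible, because the right hand side tends to zero. Finally, if $\varphi$ has finitely many fixed points, some point of $\bigcup P_m$ has minimal period at least $p$, and $p$ is arbitrary.
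\end{proof}

The main new ingredient is Theorem \ref{thm:gap}. Let us explain the idea of its proof. If all bars are long, the fundamental class of any covering is, within an action window $(a,\,b)$, a sum of classes of bounded diameter. In a large covering, each of these classes comes from a Hamiltonian which is constant outside a displaceable set. Under iteration, the bars of such a Hamiltonian stay bounded. Thus high powers of these classes should vanish in long windows, and so should the fundamental class. The pair-of-pants product does not suffice to implement this idea, for it does not make windows longer. We use instead an operation
\[
\Psi\colon \HF^{(a,\,b)}_{ev}(H)\to\HF^{(pa,\,pb)}_{ev}(H^{\nat p}),
\]
obtained by adding correction terms to the $p$th power.

\begin{Remark}
The operation $\Psi$ is a filtered Floer theoretic form of Kudo's transgression theorem, \cite{Ku}, in the setting of configuration spaces of the plane, \cite{Co}; cf.\ \cite{AGV} for related operations. Proposition \ref{prop:growth} combines the persistence of local Floer homology, \cite{GG:gap}, with Shelukhin's Smith-type inequality, \cite{Sh}. For $p=2$ and non-degenerate maps of monotone manifolds, the growth of the shortest bar is due to \c Cineli, Ginzburg and G\"urel, \cite{CGG}. Powers of the fundamental class and mean spectral invariants were applied to the Conley conjecture in \cite{GG:rev,Ci}; see also \cite[Section 5]{GG:gap}. Comparison with Hamiltonians of small support goes back to the treatment of symplectically degenerate maxima in \cite{Hi,Gi}, and passing to a covering to displace a set is familiar from Hofer geometry.
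\end{Remark}

\begin{Remark}
We do not prove the conjecture for all manifolds with $H_{odd}\neq 0$, or even with $b_1>0$. For instance, Proposition \ref{prop:examples} says nothing about blow-ups of ruled surfaces. Weak monotonicity is used only to construct Floer theory over $\F_p$ by classical methods. We expect that it can be removed with the techniques of \cite{BX}, but we make no such claim here.
\end{Remark}

\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes conventions and lists the known facts that we rely on. In Section \ref{sec:cover}, we study Floer complexes of coverings, decompose the fundamental class, and prove Proposition \ref{prop:growth}. The operation $\Psi$ is constructed in Section \ref{sec:power}, and Theorem \ref{thm:gap} is proved in Section \ref{sec:proof}. Section \ref{sec:examples}, which uses no Floer theory, contains the proof of Proposition \ref{prop:examples}.

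\section{Preliminaries}
\label{sec:prelim}

\subsection{Conventions and notation}

All manifolds and coverings are connected. Until Section \ref{sec:examples}, $M^{2n}$ is closed and weakly monotone, and hence so are its finite coverings. Hamiltonians are functions on $S^1\times M$, where $S^1=\R/\Z$, and $\|H\|$ is the $\sup$-norm. We set $i_{X_H}\omega=-dH$. The action of a loop $x$ with capping $w$ is
\[
A_H(x)=-\int_w\omega+\int_{S^1}H_t(x(t))\,dt.
\]

We fix a compatible, time-independent almost complex structure $J$ for which all simple holomorphic spheres are regular, and use the associated metric. Thus there are no holomorphic spheres with $c_1<0$, and those with $c_1=0$ sweep out a set of codimension at least four. A Hamiltonian is \emph{regular} if it is non-degenerate and satisfies, together with $J$, the transversality requirements of \cite{HS}. Regular Hamiltonians are $C^\infty$-dense.

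Objects on $M$ and their pull-backs to a covering are denoted by the same letters. Contractible orbits, Floer trajectories between them, and spheres all lift to coverings. Hence pull-backs of regular data are regular. Note also that if all balls of radius $R$ are displaceable in $M'$, the same is true in every finite covering of $M'$.

\subsection{Floer homology}

Let $\Lambda$ be the field of series $\sum a_iT^{\lambda_i}$ with $a_i\in\F_p$ and real $\lambda_i\to\infty$, and let $\nu$ be its valuation. For a regular $H$, the Floer complex $(\CF(H),\p)$ is the $\Lambda$-vector space generated by the one-periodic orbits, each with a fixed capping. The \emph{level} of a chain is
\[
\ell\Big(\sum\lambda_x x\Big)=\max\big(A_H(x)-\nu(\lambda_x)\big).
\]
Trajectories are weighted so that each lowers the level by its energy. The complex is $\Z_2$-graded, with the fundamental class even, and its homology is canonically $H_*(M;\Lambda)$; see \cite{HS,MS}. We set
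\[
\HF^{(a,\,b)}(H)=H\big(\{\ell<b\}/\{\ell<a\}\big).
\]
A map is \emph{filtered} if it does not raise the level. For $G>H$, a decreasing homotopy gives a filtered continuation map $f\colon\CF(G)\to\CF(H)$, which induces the identity on $H_*(M;\Lambda)$.

The spectral invariant $c(\alpha,H)$ is the infimum of the levels of cycles representing $\alpha\in H_*(M;\Lambda)$. It extends to all $H$ by continuity, and we write $c(H;M)=c([M],H)$. We need the following facts.

\begin{itemize}
\item[(FH1)] If $K\leq H+C$ for a constant $C$, then $c(\alpha,K)\leq c(\alpha,H)+C$. Furthermore, $c(0;M)=0$ and $c(H^{\nat p};M)\leq p\,c(H;M)$; see \cite{MS}.

\item[(FH2)] For a finite covering $M'\to M$, we have $c(H;M')\leq c(H;M)$. Indeed, sending an orbit to the sum of its lifts is a filtered chain map taking $[M]$ to $[M']$.

\item[(FH3)] The complex $\CF(H)$ is an orthogonal direct sum of a complex with zero differential and two-dimensional complexes spanned by $y_j$ and $\p y_j$. The numbers $\beta_j=\ell(y_j)-\ell(\p y_j)$, listed as $\beta_1\leq\dots\leq\beta_r$, are the lengths of the (finite) \emph{bars}. For non-degenerate $H$ and $K$, there is a partial matching of the bars such that matched lengths differ by at most $2\|H-K\|$ and unmatched bars have length at most $2\|H-K\|$. See \cite{UZ}.
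\end{itemize}

The decomposition in (FH3) exists for any finite-dimensional filtered complex with an orthogonal basis, if bars of zero length are allowed. It shows that $\p$ lowers the level by at least $\beta_1$, and that every boundary $z$ has a primitive of level at most $\ell(z)+\beta_r$. Also, $\beta_1+\dots+\beta_j$ is the least valuation of a $j\times j$ minor of $\p$ in an orthogonal basis of level zero. Changing $\ell$ by at most $\eta$ changes each $\beta_j$ by at most $2\eta$, and bars of positive length are invariant under filtered homotopy equivalence.

\begin{itemize}
\item[(FH4)] For every displaceable compact set $S$ there is a constant $e=e(S)$ with the following property. Let $F\leq 0$ be supported in $S^1\times S$, let $C\in\R$, and let $G$ be regular with $\|G-F-C\|\leq 1$. Then all bars of $G$ have length at most $e$, and $c(\alpha,G)\geq c(\alpha,0)+C-e$ for all $\alpha$.
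\end{itemize}

The first assertion is \cite[Theorem 1.1(iv)]{U2}, and the second is the energy--capacity inequality for spectral invariants, \cite{U1}. On weakly monotone manifolds, both proofs work over any field.

The last fact is the filtered localization theorem for the equivariant pair-of-pants product of \cite{Se,ShZ}. It is proved in \cite{Sh} for monotone manifolds and in \cite{Su} and \cite[Section 5]{AL} for weakly monotone ones; see also \cite{BX}.

\begin{itemize}
\item[(FH5)] Let $H$ and $H^{\nat p}$ be non-degenerate. The $\Z_p$-Tate complex of $H^{\nat p}$ consists of two copies of $\CF(H^{\nat p})$ with the ground field extended to $\F_p(\!(u)\!)$. Its differential is a power series in $u$ with filtered coefficients. The constant term is block triangular, with Floer differentials of $H^{\nat p}$ on the diagonal. The homology of this complex has dimension $2\dim H_*(M;\F_p)$, and its positive bar lengths are the numbers $p\beta_j(H)$, each taken twice.
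\end{itemize}

Assume in addition that $H$ and $H^{\nat p}$ have equally many one-periodic orbits, and hence the same number $r$ of bars. Then the Tate differential has rank $2r$, so it has no bars of zero length. Pick a $j\times j$ minor of least valuation in each diagonal block. The product of these two minors is, up to sign, the constant term of a $2j\times 2j$ minor of the Tate differential. Thus, as in \cite{Sh},
\begin{equation}
\label{eq:smith}
p\sum_{i\leq j}\beta_i(H)\leq\sum_{i\leq j}\beta_i(H^{\nat p})\quad\text{for all } j\leq r.
\end{equation}
This inequality is our only use of equivariant Floer theory.

\subsection{Local Floer homology}

Under a small regular perturbation, an isolated one-periodic orbit $x$ of $H$ splits into non-degenerate orbits. Together with the trajectories staying near $x$, they form a complex whose homology is the local Floer homology $\HF(H,x)$. When $H$ has finitely many one-periodic orbits, set $N(H)=\sum_x\dim_{\F_p}\HF(H,x)$.

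\begin{itemize}
\item[(LF)] If $p$ is admissible and every $p$-periodic orbit of $H$ is an iterated one-periodic orbit, then $N(H^{\nat p})=N(H)$.
\end{itemize}

This follows from the persistence theorem of Ginzburg and G\"urel, \cite[Theorem 1.1]{GG:gap}. That theorem is local, and it holds over any field; cf.\ \cite{Sh}.

\section{Floer complexes of finite coverings}
\label{sec:cover}

Throughout this section, $H$ is a Hamiltonian on $M$ with finitely many one-periodic orbits. The essential point is that the constants below do not depend on the covering.

\subsection{Diameter of Floer trajectories}

Fix $\delta\in(0,1)$, smaller than the injectivity radius of $M$, such that in every covering distinct one-periodic orbits of $H$ satisfy $\dist(x(t),y(t))>3\delta$ for all $t$. We take $\delta$ small enough for the $\delta$-neighborhoods of the orbits to compute local Floer homology. By the Arzel\`a--Ascoli theorem, there is $\sigma>0$ such that
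\begin{equation}
\label{eq:PS}
\|\dot\gamma-X_H(\gamma)\|_{L^2}<2\sigma
\ \Longrightarrow\
\gamma\text{ is uniformly $\delta$-close to an orbit of }H
\end{equation}
for contractible loops $\gamma$ in $M$, and hence in all coverings. The next lemma is of a standard type; cf.\ \cite{He,Gr}.

\begin{Lemma}
\label{lem:diam}
For every $E>0$ there is $\rho=\rho(E)$ with the following property. Let $x$ be a one-periodic orbit of $H$ in a finite covering $M'$, and let $u\colon\R\times S^1\to M'$ satisfy
\[
\p_su+J(\p_tu-X_K)=0,\qquad \int|\p_su|^2\,ds\,dt\leq E.
\]
Here $K$ may depend on $(s,t)$, and $X_K$ is sufficiently $C^1$-close to $X_H$ on the set $\R\times S^1\times B(x(0),\rho)$. If $u(s,\cdot)$ is uniformly $\delta$-close to $x$ for $s\ll0$, then the image of $u$ lies in the ball $B(x(0),\rho-1)$.
\end{Lemma}

\begin{proof}
Take $\rho$ large, and suppose that $u$ first reaches the sphere of radius $\rho-1$ at $s=s_1$. View $s\mapsto u(s,\cdot)$, $s\leq s_1$, as a path in the space of loops with the $L^2$-distance. The $\delta$-balls about the orbits of $H$ in this space are at least $\delta$ apart. Outside these balls we have $\|\p_su\|_{L^2}\geq\sigma$ by \eqref{eq:PS}. Hence the part of the path outside the balls has length at most $E/\sigma$, and the path passes from one ball to another at most $E/(\sigma\delta)$ times. Therefore it stays within $L^2$-distance $3E/\sigma+2\delta$ of $x$.

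Choose $s_0\in[s_1-1,\,s_1]$ with $\|\p_su(s_0,\cdot)\|^2_{L^2}\leq E$. The loop $u(s_0,\cdot)$ has length at most $\sqrt E+\sup|X_H|+1$. It therefore lies in $B(x(0),\rho_1)$, where $\rho_1$ depends only on $E$, $H$ and $J$. Consequently, $u([s_0,s_1]\times S^1)$ meets all spheres about $x(0)$ with radii between $\rho_1$ and $\rho-1$.

The graph of $u$ is a holomorphic curve in $\R\times S^1\times M'$. Over $B(x(0),\rho)$, the almost complex structure in question obeys $C^1$-bounds independent of $M'$ and $K$. In this region, the part of the graph with $s_0-1\leq s\leq s_1+1$ has area at most $C_1(1+E)$. By the monotonicity lemma, \cite{Si}, it has area at least $C_2>0$ in each of at least $\rho-\rho_1-2$ disjoint balls of radius $1/2$. The constants $C_1$ and $C_2$ depend only on $H$ and $J$. For large $\rho$ this is a contradiction.
\end{proof}

\subsection{Short and long bars}
\label{sec:bars}

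Let $\tH$ be a regular Hamiltonian on $M$ which is $C^2$-close to $H$, and let $M'$ be a covering of degree $d$. Every orbit of $\tH$ in $M'$ is close to a unique orbit of $H$, which we call its \emph{parent}. We cap the two orbits consistently. Define a second level function $\ell'$ on $\CF(\tH;M')$ by assigning to each orbit the action of its parent. Then $|\ell-\ell'|\leq\eta$, where $\eta\to0$ as $\tH\to H$.

By the mean value inequality and \eqref{eq:PS}, there is $\epsilon>0$, independent of $\tH$ and $M'$, such that every Floer trajectory of $\tH$ with energy less than $2\epsilon$ stays $\delta$-close to a single orbit of $H$. Thus
\[
\p=\p_0+\p_1,
\]
where $\p_0$ is the sum of the local differentials and $\p_1$ lowers $\ell'$ by at least $\epsilon$.

We now apply homological perturbation, as in \cite{Sh}. Let $Y=\bigoplus_x\HF(H,x)\otimes\Lambda$, where $x$ runs over the orbits of $H$ in $M'$. Choose, over $\F_p$, a contraction of each local complex onto its homology, with inclusion $i_0$, projection $\pi_0$ and homotopy $h_0$, so that $i_0\pi_0-1=\p_0h_0+h_0\p_0$. Set
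\begin{equation}
\label{eq:hpl}
\iota=\sum_{j\geq0}(h_0\p_1)^ji_0,\qquad \p_Y=\pi_0\p_1\iota.
\end{equation}
The perturbation lemma asserts that $\iota\colon(Y,\p_Y)\to(\CF(\tH;M'),\p)$ is a homotopy equivalence, with all maps and homotopies filtered for $\ell'$.

The differential $\p_Y$ lowers $\ell'$ by at least $\epsilon$. Denote by $n(\tH)$ the number of one-periodic orbits of $\tH$ in $M$. Comparing dimensions, we see that for $\ell'$ exactly
\begin{equation}
\label{eq:short}
d\big(n(\tH)-N(H)\big)/2
\end{equation}
bars of $\CF(\tH;M')$ have zero length, and the remaining bars are those of $Y$. Accordingly, for $\ell$, there are \eqref{eq:short} \emph{short} bars, of length at most $2\eta$. All other bars are \emph{long}: their lengths are within $2\eta$ of the bar lengths of $Y$, and hence at least $\epsilon-2\eta$.

By (FH3), the lengths of the long bars converge as $\tH\to H$. By definition, $\beta_{\min}(H;M')$ is the least of the limits. In particular,
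\begin{equation}
\label{eq:positive}
\hb(H)\geq\epsilon>0.
\end{equation}
Applying (FH3) to $\tH$ and to a much closer approximation of $H$, we also see that the short bars have length at most $2\|\tH-H\|$. By continuity, these statements about bars hold for all non-degenerate $\tH$ close to $H$, regular or not.

\subsection{Decomposition of the fundamental class}

\begin{Lemma}
\label{lem:decomp}
For every $D$ with $0<D<\hb(H)$ there is $R_0$ with the following property. Let $M'$ be a finite covering, let $b>c(H;M')$, and let $\tH$ be a regular Hamiltonian on $M$ sufficiently $C^2$-close to $H$. Then $\CF(\tH;M')$ contains an even cycle $z$ representing $[M']$ and even chains $y_1,\dots,y_k$ such that
\begin{itemize}
\item[(i)] $\ell(z)<b$ and $\ell(y_i)<b$;
\item[(ii)] $\ell(\p y_i)<b-D$ and $\ell(z-\sum y_i)<b-D$;
\item[(iii)] for each $i$, the parents of all orbits entering $y_i$ have initial points in one ball of radius $R_0$.
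\end{itemize}
\end{Lemma}

\begin{proof}
When $\tH$ is close to $H$, all bars of $Y$ are longer than $D$. Hence $\p_Y$ lowers the level $\ell'$ of \emph{every} element by more than $D$. Moreover, $[M']$ is represented by $z=\iota(v)$ for an even cycle $v\in Y$ with $\ell'(v)<b-\eta$.

Write $v=\sum v_i$, where $v_i$ is the component of $v$ at an orbit $x_i$ of $H$. Then
\[
\ell(\iota v_i)<b\quad\text{and}\quad \ell(\p\iota v_i)=\ell(\iota\p_Yv_i)<b-D.
\]
Let $y_i$ be obtained from $\iota v_i$ by discarding all monomials of level less than $b-D$. Then (i) and (ii) hold.

By \eqref{eq:hpl}, every monomial of $y_i$ is reached from $x_i$ by a succession of trajectories contributing to $\p_1$, alternating with applications of $h_0$. The latter do not change the parent. Each trajectory lowers $\ell'$ by at least $\epsilon$, and the total drop is less than $D$. Hence there are at most $D/\epsilon$ trajectories, each of energy at most $D+1$. By Lemma \ref{lem:diam}, (iii) holds with $R_0=\rho(D+1)D/\epsilon$.
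\end{proof}

\subsection{Proof of Proposition \ref{prop:growth}}

The first assertion is \eqref{eq:positive}. To derive the second from \eqref{eq:smith}, we need approximations of $H$ whose short bars have small total length.

\begin{Lemma}
\label{lem:approx}
There are non-degenerate Hamiltonians $H_k$, converging to $H$ in $C^\infty$, such that $n(H_k)\,\|H_k-H\|\to0$.
\end{Lemma}

\begin{proof}
Near the initial point of each orbit, $\varphi_H$ has a generating function $F$; see, e.g., \cite[Section 4.2]{GG:gap}. It is defined on a closed cube whose center is its only critical point. Since $F$ is smooth, Jackson's theorem provides polynomials $F_k$ of degree at most $k$ such that every $C^r$-norm of $F_k-F$ decays faster than any power of $k$. Adding very small linear functions, we can make the polynomials $F_k$ Morse. By B\'ezout's theorem, $F_k$ then has at most $k^{2n}$ critical points.

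Fix a cut-off function $\chi$, supported inside the cube and equal to one near its center. For large $k$, all critical points of $F+\chi(F_k-F)$ lie in the interior of the set $\{\chi=1\}$. The functions $F+s\chi(F_k-F)$, $s\in[0,1]$, generate maps $\varphi_H\psi_s$, where $\psi_s$ is a Hamiltonian isotopy supported near the fixed point. By the Hamilton--Jacobi equation, its Hamiltonian also decays faster than any power of $k$ in every $C^r$-norm. Reparametrize these isotopies, one for each orbit, to be stationary near $s=0,1$, and compose the flow of $H$ with them. The resulting Hamiltonians $H_k$ are non-degenerate and have $n(H_k)=O(k^{2n})$.
\end{proof}

We claim that for large $k$ every $p$-periodic orbit of $H_k$ is an iterated one-periodic orbit. By compactness and the hypothesis on $H$, the points $z_0,\dots,z_p=z_0$ visited by such an orbit at integer times are close to the initial point of a one-periodic orbit of $H$. Let $A$ be the linearization of $\varphi_H$ at that point. In a chart, $z_{j+1}-z_j=A_j(z_1-z_0)$, where the matrix $A_j$ is close to $A^j$. Summing over $j$, we obtain
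\[
(A_0+\dots+A_{p-1})(z_1-z_0)=0.
\]
Since $p$ is admissible, $I+A+\dots+A^{p-1}$ is invertible. Hence $z_1=z_0$, as claimed; cf.\ \cite[Section 7]{GG:gap}. Admissibility also implies that $H_k^{\nat p}$ is non-degenerate.

Fix a covering $M'$ of degree $d$. By the claim, (LF) and \eqref{eq:short}, the Hamiltonians $H_k$ and $H_k^{\nat p}$ have on $M'$ the same number of bars and the same number $s_k\leq d\,n(H_k)$ of short bars. If there are no long bars, $\beta_{\min}(H^{\nat p};M')=\infty$. Otherwise, \eqref{eq:smith} on $M'$ with $j=s_k+1$ yields
\[
p\,\beta_{s_k+1}(H_k)\leq\beta_{s_k+1}(H_k^{\nat p})+2p\,s_k\|H_k-H\|.
\]
By Lemma \ref{lem:approx}, the last term tends to zero. In either case,
\[
p\,\beta_{\min}(H;M')\leq\beta_{\min}(H^{\nat p};M').
\]
Taking the infimum over $M'$ completes the proof. \qed

\section{The power operation}
\label{sec:power}

In this section, we construct the operation $\Psi$. For transversality reasons, its target is a Hamiltonian slightly smaller than $H^{\nat p}$. Let us call an even class in $\HF^{(a,\,b)}(H)$ \emph{deep} if it has an even representative $x$ with
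\[
\ell(\p x)<b-p(b-a).
\]
Deep classes form a subgroup.

\begin{Proposition}
\label{prop:power}
For regular Hamiltonians $H$ and $H'<H^{\nat p}$ and for $a<b$, there is a map
\[
\Psi\colon\HF_{ev}^{(a,\,b)}(H)\to\HF_{ev}^{(pa,\,pb)}(H'),
\]
not necessarily additive, with the following properties.
\begin{itemize}
\item[(P1)] The class of a cycle representing $[M]$ is sent to the class of a cycle representing $[M]$.
\item[(P2)] The map $\Psi$ sends deep classes to deep classes and is additive on them.
\item[(P3)] Let $G>H$ and $G'>H'$ be regular, with $G'<G^{\nat p}$. Then $\Psi$ commutes with the continuation maps: $f\circ\Psi=\Psi\circ f$.
\end{itemize}
\end{Proposition}

\subsection{Products parametrized by polynomials}

Let $Q$ be the space of monic complex polynomials of degree $p$ with simple roots, i.e., the space of unordered configurations of $p$ points in $\C$. For $q\in Q$, let $\Sigma_q$ be the complement of the roots. Define $(s,t)\colon\Sigma_q\to\R\times S^1$ by
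\[
q(w)=e^{2\pi(s+it)}.
\]
This is a branched covering of degree $p$; cf.\ \cite{AS}. Near each root, $(s,t)$ are coordinates on a negative cylindrical end. Near infinity, the branch of $q^{1/p}$ asymptotic to $w$ gives coordinates $(s',t')$ on a positive end, with $s=ps'$ and $t=pt'$. All these coordinates are canonical. Thus the monodromy along a loop in $Q$ permutes the negative ends and does not rotate any end.

Fix a compact, smoothly triangulated deformation retract $Q_0\subset Q$. Let $W$ be the simplicial chain complex, over $\F_p$, of its preimage in the space of ordered configurations. This preimage is connected, and $W$ is a complex of free modules over the symmetric group $S_p$. For a $\Z_2$-graded complex $C$, set
\[
\mathcal D(C)=W\otimes_{S_p}C^{\otimes p},
\]
where $S_p$ acts with Koszul signs. When $C=\CF(H)$, the tensor power is taken over $\Lambda$, and the level of a tensor product is the sum of the levels of its factors.

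A \emph{datum from $H$ to $H'$} is a family of functions $K\colon\Sigma_q\times M\to\R$, depending smoothly on $q\in Q_0$, such that
\begin{itemize}
\item $K\,dt=H_t\,dt$ for $s\ll0$ and $K\,dt=H'_{t'}\,dt'$ for $s\gg0$;
\item $d_\Sigma K\wedge dt\leq0$, with strict inequality over some annulus in the positive end.
\end{itemize}
The set of data is convex. It is non-empty: take $K=H_t$ away from the positive end and then decrease from $H^{\nat p}$ to $H'$ along that end.

Consider solutions $u\colon\Sigma_q\to M$ of the equation $(du-X_K\,dt)^{0,1}=0$, asymptotic to orbits $x_1,\dots,x_p$ at the negative ends and to an orbit $y$ at the positive end. With cappings matched by $u$, Stokes' formula gives
\begin{equation}
\label{eq:energy}
\sum A_H(x_i)-A_{H'}(y)=\frac12\int|du-X_K\,dt|^2-\int (d_\Sigma K\wedge dt)(u)\geq0.
\end{equation}

Perturbations of $K$ supported over the annulus preserve the conditions on a datum. By unique continuation, they suffice to make the moduli spaces of pairs $(q,u)$ regular over every simplex of $Q_0$, and to make their evaluation maps transverse to the simple holomorphic spheres; see \cite{HS,MS}. No equivariant transversality is involved, because the data are chosen over the unordered space $Q_0$.

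Since $J$ is independent of all parameters, bubbling does not occur in the moduli spaces of dimension at most one, whatever the dimension of the simplex. Indeed, bubbles with positive total Chern number would leave a configuration of negative expected dimension. Spheres with $c_1=0$ have codimension at least four, and hence miss the at most three-dimensional set swept out by the solutions.

We count the rigid pairs $(q,u)$ over each simplex, with the standard orientations. Relabeling the roots changes the count by the Koszul sign. The ends of the one-dimensional moduli spaces come from the faces of the simplex and from breaking off a Floer trajectory. Thus we obtain a chain map
\[
\mathfrak m\colon\mathcal D(\CF(H))\to\CF(H'),
\]
which is filtered by \eqref{eq:energy}. For a fixed vertex $w_0\in W$, the map $\mu=\mathfrak m(w_0\otimes\,\cdot\,)$ is the usual $p$-fold pair-of-pants product.

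In the setting of (P3), there is a filtered chain homotopy $\mathfrak h$ such that
\begin{equation}
\label{eq:natural}
f\circ\mathfrak m-\mathfrak m\circ\mathcal D(f)=\p\mathfrak h+\mathfrak h\p.
\end{equation}
To see this, attach the homotopy from $G'$ to $H'$ to the positive end of the datum from $G$ to $G'$. Likewise, attach the homotopy from $G$ to $H$ to all negative ends of the datum from $H$ to $H'$, using necks of equal length. Both procedures yield data from $G$ to $H'$ on the same family of surfaces. By convexity, they can be joined into one family, parametrized by $\R$, in which the necks become infinitely long at $\pm\infty$. Counting rigid solutions over the products of the simplices with $\R$ gives $\mathfrak h$. Transversality and compactness hold as above.

\subsection{The transgression chain}

Let $V$ be the complex over $\F_p$ spanned by an even generator $v$ and by $v'=\p v$. Write $\mathcal D(V)=\mathcal D_0\oplus\dots\oplus\mathcal D_p$, where $\mathcal D_j$ is spanned by the tensors with exactly $j$ factors $v'$. The differential maps $\mathcal D_j$ to $\mathcal D_j\oplus\mathcal D_{j+1}$. The following is the form of Kudo's theorem that we need.

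\begin{Lemma}
\label{lem:kudo}
There is an even chain $\kappa\in\mathcal D(V)$ whose component in $\mathcal D_0$ is $w_0\otimes v^{\otimes p}$ and such that $\p\kappa\in\mathcal D_p$.
\end{Lemma}

\begin{proof}
Let $\Delta$ be the simplex with vertices $1,\dots,p$. To a word in $v$ and $v'$ assign the face of $\Delta$ spanned by the positions of the letter $v$. This identifies $V^{\otimes p}$, up to a shift of degree, with the augmented chain complex of $\Delta$ tensored with the sign representation. The word $v^{\otimes p}$ corresponds to the top face, and $(v')^{\otimes p}$ to the empty face.

Let $\xi\to Q_0$ be the real vector bundle associated with the standard $(p-1)$-dimensional representation of $S_p$. Its disk bundle is the associated bundle with fiber $\Delta$. Denote by $\F_p^\pm$ the local system on $Q_0$ given by the sign representation, which is the orientation system of $\xi$. Then $\mathcal D(V)/\mathcal D_p$ is the cellular chain complex of the disk bundle with coefficients in $\F_p^\pm$. Its quotient $\mathcal D_0$ is the chain complex relative to the sphere bundle. In degree $p-1$, the projection therefore induces the map
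\[
H_{p-1}(Q_0;\F_p^\pm)\to H_0(Q_0;\F_p)=\F_p
\]
given by evaluation of the Euler class of $\xi$.

This Euler class is non-zero modulo $p$; see \cite{Co} or \cite[Section 4]{BZ}. (The space $Q$ has a cellular model with a single top cell, of dimension $p-1$. Its twisted incidence numbers are $\pm\binom pj$, $0<j<p$, so it is a cycle modulo $p$. The Euler class takes the value $\pm1$ on this cell.) Hence $\mathcal D(V)/\mathcal D_p$ contains a cycle whose projection is homologous to $w_0\otimes v^{\otimes p}$. After adding a boundary, the projection is equal to $w_0\otimes v^{\otimes p}$. Any even lift of this cycle to $\mathcal D(V)$ can be taken as $\kappa$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:power}}

An even chain $x\in\CF(H)$ determines a chain map $V\to\CF(H)$ sending $v$ to $x$, and hence a chain map $x_*\colon\mathcal D(V)\to\mathcal D(\CF(H))$. Set
\[
\Psi(x)=\mathfrak m(x_*\kappa).
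\]
The elements of $x_*\mathcal D_j$ have level at most $(p-j)\ell(x)+j\ell(\p x)$, and $\ell(\p x)\leq\ell(x)$. Therefore, by Lemma \ref{lem:kudo},
\begin{gather}
\label{eq:levels}
\ell(\Psi(x))\leq p\,\ell(x),\qquad \ell(\p\Psi(x))\leq p\,\ell(\p x),\\
\label{eq:leading}
\ell\big(\Psi(x)-\mu(x^{\otimes p})\big)\leq(p-1)\ell(x)+\ell(\p x).
\end{gather}

\begin{Example}
For $p=2$ we can take $Q_0$ to be a circle. Then $\mathfrak m$ consists of the product $\mu$ and a filtered homotopy $h$ between $\mu(x\otimes y)$ and $\mu(y\otimes x)$. In this case, $\Psi(x)=\mu(x\otimes x)+h(x\otimes\p x)$ and $\p\Psi(x)=h(\p x\otimes\p x)$.
\end{Example}

By \eqref{eq:levels}, $\Psi$ takes cycles of the window $(a,\,b)$ to cycles of the window $(pa,\,pb)$. Let us show that it descends to homology. Assume that $x'=x+\p w+y$, where $w$ is odd, $y$ is even, $\ell(w)<b$ and $\ell(y)<a$. The two chain maps $V\to\CF(H)$ are then homotopic via the map $\theta$ with $\theta(v)=w$ and $\theta(v')=y$. Since $W$ is free over $S_p$, the maps $x_*$ and $x'_*$ are related by a homotopy $\Theta$ which acts on each factor of $V^{\otimes p}$ by $x$, $x'$ or $\theta$; see \cite[Lemma 1.1]{Ma}. Each of these three maps sends $v$ below level $b$ and $v'$ below level $a$. Hence
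\[
\Psi(x')-\Psi(x)=\p\,\mathfrak m(\Theta\kappa)+\mathfrak m(\Theta\p\kappa),
\]
where $\ell(\mathfrak m(\Theta\kappa))<pb$ and, since $\p\kappa\in\mathcal D_p$, also $\ell(\mathfrak m(\Theta\p\kappa))<pa$. Thus $\Psi$ is well defined on homology.

If $\p x=0$, we have $\Psi(x)=\mu(x^{\otimes p})$. This proves (P1), since $[M]$ is the unit for the product. Evaluating \eqref{eq:natural} on $x_*\kappa$, we get
\[
f\Psi(x)-\Psi(fx)=\p\,\mathfrak h(x_*\kappa)+\mathfrak h(x_*\p\kappa),
\]
and (P3) follows from the same level estimates.

It remains to prove (P2). Deep classes are sent to deep classes by \eqref{eq:levels}. Let $x$ and $y$ be even chains of level less than $b$ whose boundaries have level less than $pa-(p-1)b$. By \eqref{eq:leading}, modulo chains of level less than $pa$,
\[
\Psi(x+y)-\Psi(x)-\Psi(y)\equiv\sum\mu(\zeta),
\]
where $\zeta$ runs over the words of length $p$ in $x$ and $y$ containing both letters. For $g\in S_p$, choose a one-chain $w_1\in W$ with $\p w_1=g^{-1}w_0-w_0$. Then
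\[
\p\,\mathfrak m(w_1\otimes\zeta)=\mu(g\zeta)-\mu(\zeta)-\mathfrak m(w_1\otimes\p\zeta),
\]
and the last term has level less than $pa$. Hence the class of $\mu(\zeta)$ in $\HF^{(pa,\,pb)}(H')$ depends only on the number $j$ of letters $x$ in $\zeta$. There are $\binom pj$ such words, and this number is divisible by $p$ for $0<j<p$. \qed

\section{Proof of Theorem \ref{thm:gap}}
\label{sec:proof}

Fix $b>\hc(H)$ and $L>0$ with $pL<\hb(H)$, and set $a=b-L$. It suffices to show that
\begin{equation}
\label{eq:goal}
\hc_\infty(H)\leq a.
\end{equation}

\subsection{The choice of a covering}

Let $R_0$ be given by Lemma \ref{lem:decomp} with $D=pL$, and set $R=R_0+\rho(L+1)$. Any two finite coverings are dominated by a third. Hence, by (FH2) and virtual displaceability, there is a finite covering $M'$ such that $c(H;M')<b$ and all closed balls of radius $R+1$ in $M'$ are displaceable. The rest of the argument takes place on $M'$.

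Let $H_0$ be a regular Hamiltonian, pulled back from $M$ and $C^\infty$-close to $H$. Take $z$ and $y_1,\dots,y_k$ in $\CF(H_0)$ as in Lemma \ref{lem:decomp}. The classes $[y_i]\in\HF^{(a,\,b)}(H_0)$ are deep, and
\begin{equation}
\label{eq:sum}
[z]=\sum[y_i].
\end{equation}

Let $B_i\subset B_i^+$ be the closed balls of radii $R$ and $R+1$ concentric with the ball associated with $y_i$ in part (iii) of the lemma. Choose smooth functions $\chi_i\colon M'\to[0,1]$, equal to zero on $B_i$ and to one outside $B_i^+$. Set
\[
C=\max H_0+L,\qquad G^i=(1-\chi_i)H_0+\chi_iC.
\]
Then $G^i\geq H_0$, with equality on $B_i$. The function $G^i-C$ is non-positive and supported in $S^1\times B_i^+$. Let $e>0$ be a constant serving in (FH4) for all the balls $B_i^+$.

\subsection{Lifting the summands}

We claim that for every regular Hamiltonian $G^i_0>H_0$ sufficiently $C^\infty$-close to $G^i$,
\begin{equation}
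\label{eq:lift}
[y_i]=f[y'_i]\quad\text{for some }[y_i']\in\HF_{ev}^{(a,\,b)}(G^i_0).
\end{equation}
To compute $f$, use a regular decreasing homotopy close to the linear one. On $B_i$, both $G^i_0$ and this homotopy are $C^\infty$-close to $H_0$. The orbits entering $y_i$ are non-degenerate and lie in the interior of $B_i$. Hence they persist as orbits of $G_0^i$. Let $y'_i$ be the corresponding chain. For a small perturbation, $\ell(y_i')<b$.

Only trajectories of energy less than $L$ contribute monomials of level at least $a$ to $\p y'_i$ and to $f(y'_i)$. By Lemma \ref{lem:diam} and the choice of $R$, all trajectories of energy at most $L+1$ issuing from the orbits in question stay in $B_i$, at distance at least one from its complement. This applies to Floer trajectories of $G_0^i$ and of $H_0$, and also to continuation trajectories.

In that region, the equations for $G^i_0$ and for the homotopy are small perturbations of the Floer equation for $H_0$, which is regular. By compactness and the implicit function theorem, they have the same signed counts of rigid solutions in this energy range. In other words, the relevant trajectories of $G^i_0$ correspond to the trajectories of $H_0$ of index one. The relevant continuation trajectories correspond to the trajectories of $H_0$ of index zero, which are stationary. Since $\ell(\p y_i)<b-pL<a$, we conclude that $\ell(\p y'_i)<a$ and $\ell(f(y'_i)-y_i)<a$. This proves \eqref{eq:lift}.

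\subsection{Iteration}

Fix $m\geq1$. Choose $G^i_0$ as above and then, inductively for $0\leq j<m$, regular Hamiltonians on $M'$ with
\[
H_{j+1}<H_j^{\nat p},\qquad G^i_{j+1}<(G^i_j)^{\nat p},\qquad H_{j+1}<G^i_{j+1}.
\]
All perturbations can be made so small that
\begin{equation}
\label{eq:close}
\big\|H_m-H_0^{\nat p^m}\big\|\leq1\quad\text{and}\quad
\big\|G^i_m-(G^i)^{\nat p^m}\big\|\leq1.
\end{equation}
Apply $\Psi$ to \eqref{eq:sum} $m$ times. By (P2), (P3) and \eqref{eq:lift},
\[
\Psi^m[z]=\sum\Psi^m[y_i]=\sum f\big(\Psi^m[y_i']\big)
\quad\text{in }\HF^{(p^ma,\,p^mb)}(H_m).
\]
By (P1), the left hand side is the class of a cycle $z_m$ representing $[M']$. Thus, on the chain level,
\begin{equation}
\label{eq:chain}
z_m=\sum f(w_i)+\p v+r,
\end{equation}
where $\ell(r)<p^ma$, and the chains $w_i\in\CF(G^i_m)$ satisfy $\ell(w_i)<p^mb$ and $\ell(\p w_i)<p^ma$.

\subsection{Displacement}

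The function $(G^i)^{\nat p^m}-p^mC$ is non-positive and supported in $S^1\times B_i^+$. By \eqref{eq:close}, we can apply (FH4) to $G^i_m$, with the constant $e$ \emph{independent of $m$}. The bound on the bars provides chains $w_i'$ such that
\[
\p w'_i=\p w_i\quad\text{and}\quad\ell(w'_i)<p^ma+e.
\]
Let $\alpha_i\in H_*(M';\Lambda)$ be the class of the cycle $w_i-w'_i$. Then $c(\alpha_i,G^i_m)<p^mb+e$. The second part of (FH4) gives
\[
c(\alpha_i,0)\leq p^m(b-C)+2e.
\]
Hence, by (FH1), \eqref{eq:close} and the choice of $C$,
\[
c(\alpha_i,H_m)\leq p^m(b-C+\max H_0)+2e+1=p^ma+2e+1.
\]
On the other hand, \eqref{eq:chain} shows that the class $[M']-\sum\alpha_i$ is represented by the cycle $r+\sum f(w'_i)$, whose level is less than $p^ma+e$. Therefore $c(H_m;M')\leq p^ma+2e+1$, and so
\[
\hc(H^{\nat p^m})\leq c(H^{\nat p^m};M')\leq p^m\big(a+\|H-H_0\|\big)+2e+2.
\]
Dividing by $p^m$ and letting $m\to\infty$, we obtain $\hc_\infty(H)\leq a+\|H-H_0\|$. Since $H_0$ can be taken arbitrarily close to $H$, this proves \eqref{eq:goal} and the theorem. \qed

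\section{Virtually displaceable manifolds}
\label{sec:examples}

In this section, we prove Proposition \ref{prop:examples}. All four cases are reduced to the following criterion.

\begin{Lemma}
\label{lem:criterion}
Let $\hat M\to M$ be a regular covering with residually finite deck group $\Gamma$. If every compact subset of $\hat M$ is displaceable, then $M$ is virtually displaceable.
\end{Lemma}

\begin{proof}
Given $R$, choose a compact set $Z\subset\hat M$ containing a $\Gamma$-translate of every closed ball of radius $R$. Let $S$ be a compact neighborhood of $Z$ and of the support of a Hamiltonian displacing $Z$. Only finitely many $g\neq1$ in $\Gamma$ satisfy $gS\cap S\neq\emptyset$. Pick a normal subgroup $\Gamma'$ of finite index containing none of them. Then $S$ embeds into $M'=\hat M/\Gamma'$, and the Hamiltonian descends to one displacing the image of $Z$. Every ball of radius $R$ in $M'$ is the image of such a ball in $\hat M$. Hence a deck transformation of $M'$ carries it into the image of $Z$, and the ball is displaceable.
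\end{proof}

It is enough to displace a compact set by a Hamiltonian with complete flow, since such a Hamiltonian can be cut off. In cases (b) and (c), we may assume that the fibers are connected by replacing the base with a finite covering.

\subsection{Case (a)}
By a theorem of McDuff, \cite{Mc}, the universal covering $\tilde B$ is symplectomorphic to a standard symplectic vector space. Compact subsets of $\hat M=N\times\tilde B$ are thus displaced by translations.

\subsection{Case (b)}
Fix an area form on the base and identify its universal covering with $(\R^2,dx\wedge dy)$. Let $\pi\colon\hat M\to\R^2$ be the pulled back fibration. Its deck group over $M$ is a surface group, and hence residually finite. On the $\omega$-orthogonal complement to the fibers we have $\omega=g\,\pi^*(dx\wedge dy)$. Here $g$ is a nowhere vanishing function pulled back from $M$, so $|g|$ is bounded and bounded away from zero. The Hamiltonian vector field of $x\circ\pi$ projects to $g^{-1}\p_y$. Since the fibers are compact, its flow is complete, and it eventually displaces every compact set.

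\subsection{Case (c)}
Let $\hat M\to\tilde B$ be the pulled back fibration, with the connection given by the $\tau$-orthogonal complements to the fibers. By compactness of $M$, the horizontal part of $\tau$ has norm at most some $k_0$ with respect to the metric of the base.

Fix $o\in\tilde B$ and define $r_s(\exp_o v)=\exp_o(sv)$ for $s\in[0,1]$. These maps are $1$-Lipschitz, because the curvature is non-positive. Parallel transport along radial geodesics lifts $r_s$ to maps $\hat r_s\colon\hat M\to\hat M$ which are symplectomorphisms on the fibers. The horizontal part of $\tau_s=\hat r_s^*\tau$, taken for the connection defined by $\tau_s$, again has norm at most $k_0$. Thus the forms $\omega_s=\tau_s+k\pi^*\omega_B$ are symplectic when $k>k_0$.

By Cartan's formula, $\dot\omega_s=d\lambda_s$, where $\lambda_s=\tau(\p_s\hat r_s,d\hat r_s(\cdot))$. The form $\lambda_s$ vanishes on vertical vectors, and its norm on horizontal vectors is at most $k_0\dist(o,\cdot)$. Hence the Moser vector field is horizontal and its projection to $\tilde B$ grows at most linearly. Its flow therefore exists for all $s\in[0,1]$. It follows that $(\hat M,\omega)$ is symplectomorphic to $(\hat M,\omega_0)$, which is the product of a fiber with $(\tilde B,k\omega_B)$. We conclude as in case (a).

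\subsection{Case (d)}
Let $\hat M$ be the covering with deck group $H_1(M;\Z)/\text{torsion}$. All closed one-forms on $M$ become exact on $\hat M$. Hence the loop, which we may take to start at the identity, lifts to a Hamiltonian isotopy of $\hat M$. Its end point is the deck transformation given by the class of an orbit, and this class has infinite order. A sufficiently high power of this transformation displaces any given compact set. This completes the proof of Proposition \ref{prop:examples}. \qed

\end{document}
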